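# A Madsen–Weiss theorem for all compact oriented 3-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be a compact connected oriented 3-manifold with $g$ prime summands $S^1\times S^2$, and let $P$ be the disjoint union of its other prime summands. We construct a map
$$B\mathrm{Diff}_\partial(M)\to B\mathrm{Diff}_\partial(P)\times \Omega^\infty_0\Sigma^\infty BSO(4)_+$$
that is an isomorphism on integral homology in degrees at most $(g-2)/2$. We show that the stable homology of the fibre over $B\mathrm{Diff}_\partial(P)$ does not depend on $P$. We also compute the homology obtained by stabilising with respect to all closed oriented 3-manifolds.

## 1. Introduction

For a compact oriented 3-manifold $X$, let $\mathrm{Diff}_\partial(X)$ be the group of orientation-preserving diffeomorphisms fixing the boundary pointwise. The boundary may be empty, and closed components may be permuted. Throughout, $M$ is compact, connected and oriented, and
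$$M=P_1\#\cdots\#P_r\#(S^1\times S^2)^{\#g},\qquad P=P_1\sqcup\dots\sqcup P_r .$$
The $P_i$ are irreducible and different from $S^3$; each boundary sphere of $M$ contributes a summand $D^3$. We call $g$ the *genus* and $P$ the *irreducible part* of $M$.

The cohomology of $B\mathrm{Diff}_\partial(M)$ is the ring of characteristic classes of $M$-bundles. Diffeomorphism groups of irreducible manifolds are well understood, so the basic problem is to pass from $P$ to $M$.

### Previous results

*Finiteness.* Kontsevich conjectured that $B\mathrm{Diff}_\partial(M)$ is homotopy equivalent to a finite complex when $\partial M\neq\emptyset$. Hatcher and McCullough [HM] proved this for irreducible $M$. Nariman [Na] proved homological finiteness when $g=0$ and each $P_i$ has nonempty, non-spherical boundary. Boyd, Bregman and Steinebrunner [BBS1] proved the conjecture for all orientable $M$.

*Comparison with $P$.* Realising a proposal of Hatcher, the same three authors [BBS2] constructed a splitting map from the moduli space of $M$ to that of $P$. They described its fibre as a homotopy colimit of configuration spaces, and computed the rational cohomology for $M=(S^1\times S^2)^{\#2}$.

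*Stability.* Hatcher and Wahl [HW] proved homological stability under connected sum for mapping class groups, and Lam [La] proved it for diffeomorphism groups. These theorems do not identify the stable homology.

*Stable homology.* The stable homology is known for surfaces [MW], in high even dimensions [GRW], and for $\mathrm{Aut}(F_g)$ [Ga]. The characteristic classes that give the answer in even dimensions vanish rationally for 3-manifolds [Eb]. Write $Q_0(Y_+)$ for the identity component of $\Omega^\infty\Sigma^\infty Y_+$. For the family $(S^1\times S^2)^{\#g}$, Hatcher stated the answer $Q_0(BSO(4)_+)$ in lectures [H3]. Barkan and Steinebrunner have announced a proof of this conjecture using modular $\infty$-operads [St]. I know of no written proof.

### New results

We determine the homology in a stable range for every $M$.

**Theorem A.** *There is a map*
$$(\mathfrak s,\alpha)\colon B\mathrm{Diff}_\partial(M)\longrightarrow B\mathrm{Diff}_\partial(P)\times Q_0(BSO(4)_+)$$
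*that induces an isomorphism on $H_d(-;\mathbb Z)$ whenever $g\ge 2d+2$.*

The cases $P=\emptyset$ and $P=D^3$ give Hatcher's conjecture. To my knowledge the theorem for general $P$, and Theorems B and C below, are new.

The rational cohomology of $Q_0(BSO(4)_+)$ is the free commutative algebra on the positive-degree part of $H^*(BSO(4);\mathbb Q)=\mathbb Q[e,p_1]$. This gives the analogue of the Mumford conjecture.

**Corollary.** *In degrees at most $(g-2)/2$ there is a ring isomorphism*
$$H^*(B\mathrm{Diff}_\partial(M);\mathbb Q)\cong H^*(B\mathrm{Diff}_\partial(P);\mathbb Q)\otimes\mathbb Q[\kappa_{i,j}: i,j\ge0,\ i+j>0],$$
*where $\kappa_{i,j}$ has degree $4(i+j)$.*

Like the splitting map of [BBS2], the map $\mathfrak s$ cuts along spheres, caps off, and discards copies of $S^3$. We construct it independently and do not compare the two constructions. Its fibre plays the role of Hatcher's "space of prime decompositions" discussed in [Na].

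**Theorem B.** *The restriction of $\alpha$ to the homotopy fibre of $\mathfrak s$ induces an isomorphism on $H_d(-;\mathbb Z)$ whenever $g\ge 2d+4$.*

Now let $Z_1,Z_2,\dots$ be a sequence of closed oriented prime 3-manifolds other than $S^3$, in which each such manifold occurs infinitely often. Put $M_i=Z_1\#\cdots\#Z_i$.

**Theorem C.** *With integer coefficients,*
$$\operatorname*{colim}_i H_*\big(B\mathrm{Diff}_\partial(M_i\setminus\operatorname{int}D^3)\big)\cong H_*\Big(Q_0\big((\textstyle\coprod_Z B\mathrm{Diff}^+(Z))_+\big)\Big),$$
*where $Z$ runs over the closed connected oriented irreducible 3-manifolds, including $S^3$.*

### Method

Following [Na], we use the Mather–Thurston theorem to work with discrete homeomorphism groups. We assemble these groups into a category in which spheres can be cut, lying over an infinite-dimensional cube. A surgery argument in the spirit of [MW] deforms this category onto each of two subcategories.

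In the first, the manifolds are connected of large genus, and stability identifies its homology with that of $B\mathrm{Diff}_\partial(M)$ in a range. In the second, all components are irreducible, and we compute the homology by an explicit chain contraction. Galatius's theorem is not used.

## 2. Conventions and standard facts

Manifolds are oriented topological 3-manifolds. Homeomorphisms and open embeddings preserve orientation. Spheres and balls are locally flat and lie in the interior. The boundary of a compact manifold is parametrised by the germ of a collar, and homeomorphisms respect these germs.

For $U$ without boundary, $\Gamma(U)$ is the **discrete** group of compactly supported homeomorphisms. For compact $X$ put $\Gamma(X)=\Gamma(\operatorname{int}X)$. Put $G=\Gamma(S^3)$.

We use the following classical theorems.

**(F1) Smoothing** [Mo, Bi]. A smooth structure given near a closed subset of a 3-manifold extends to the whole manifold. A sphere in a smooth 3-manifold can be made smooth by an isotopy supported in any neighbourhood of it. A locally tame finite tree $Y$ has arbitrarily small ball neighbourhoods $D$, with $D\setminus Y\cong D\setminus\{\text{point}\}$ relative to $\partial D$.

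**(F2) Disc theorem.** Two $k$-tuples of disjoint parametrised balls in a connected manifold differ by a product of homeomorphisms supported in balls.

**(F3) Prime decomposition** [Mi]. A compact manifold $X$ has a well-defined irreducible part and genus $g(X)$, both additive under disjoint union. A connected $X$ is determined by these invariants, relative to its boundary.

**(F4) Discrete and topological groups.** The group $\Gamma(\mathbb R^3)$ is acyclic [Ma]. For compact $X$, the map $B\Gamma(X)\to B\mathrm{Homeo}_\partial(X)$ is acyclic [Thu, Mc]. Moreover $\mathrm{Homeo}_\partial(X)\simeq\mathrm{Diff}_\partial(X)$ and $\mathrm{Diff}^+(S^3)\simeq SO(4)$ [Ce, H1].

**(F5) Barratt–Priddy–Quillen–Segal** [Se]. For a topological group $H$ there is a homology equivalence $B(H\wr\Sigma_\infty)\to Q_0(BH_+)$. With (F4), this gives a homology equivalence
$$\beta\colon B(G\wr\Sigma_\infty)\to Q_0(BSO(4)_+).$$

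Each homology class of $\Gamma(U)$ comes from the subgroup supported in some compact set, and inner automorphisms act trivially on homology. This proves the following.

**Support principle.** *Let $e,e'\colon U\to U'$ be open embeddings. Suppose that for each compact $K\subset U$ there is $h\in\Gamma(U')$ with $e'=he$ on $K$. Then $e$ and $e'$ induce the same map $H_*(\Gamma(U))\to H_*(\Gamma(U'))$.*

We also use two facts about posets. First, a poset is homotopy equivalent to its poset of closed intervals. Second, if $R\subset A\times B$ is downward closed and every fibre of $R\to B$ is $k$-connected, then $R$ is $k$-connected if and only if $B$ is [Qu].

### Necks and scars

A *neck* in $X$ is the germ along $S^2\times0$ of an open embedding $S^2\times\mathbb R\to\operatorname{int}X$. A *scar* is the germ at the two origins of an open embedding $\mathbb R^3\sqcup\mathbb R^3\to\operatorname{int}X$. Both are called *sites*. The *core* of a site is its sphere or its pair of points. Sites are *disjoint* if their cores are.

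Identify $S^2\times(\mathbb R\setminus0)$ with two copies of $\mathbb R^3\setminus 0$ by $(v,t)\mapsto tv$, one copy for each sign of $t$. Using this identification we can remove one kind of core and insert the other. Thus we can *cut* a neck, producing a scar, or *sew* a scar, producing a neck. These operations are canonically inverse, and they commute at disjoint sites.

Let $c(X)$ be the number of components of $X$. Cutting a neck preserves the irreducible part and raises $c(X)-g(X)$ by one. Cutting a neck in an irreducible manifold just splits off a copy of $S^3$.

## 3. Systems of spheres

The arguments of this section adapt Hatcher's sphere surgery [H2]; compare [Na, BBS1].

Consider a finite indexed family of spheres in a manifold $U$, which may meet one another. A *move* replaces a member $S$ by one or two new spheres. Together with $S$ they must bound a region $W$ homeomorphic to $S^3$ minus two or three open balls, and $W$ must miss every member that misses $S$.

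**Lemma 3.1.** *Let $B_0\subset U$ be a finite union of disjoint spheres. Finitely many moves make every member disjoint from $B_0$.*

*Proof.* Smooth $U$ so that $B_0$ is smooth. By (F1), we may replace the members one at a time by close parallel copies that are smooth and transverse to $B_0$.

Among the discs in $B_0$ bounded by a circle of intersection with a member, choose $D$ minimal under inclusion, say with $\partial D\subset S$. Then $\operatorname{int}D$ misses $S$, and $D$ misses each member that misses $S$. Let $W$ be the union of a thin collar of $S$, on the side of $D$, and a thin neighbourhood of $D$. The two new boundary spheres of $W$ together meet $B_0$ in one circle fewer than $S$ does. Induct on the total number of circles. ∎

A finite family of disjoint necks in a compact manifold is *complete* if cutting them leaves only irreducible components. A disjoint family containing a complete one is complete.

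**Lemma 3.2.** *Fix finitely many disjoint sites in a compact manifold $X$, and an infinite set of labels. Consider the complete families in $X$ that miss these sites and are indexed by finite sets of labels. Ordered by inclusion, they form a contractible poset.*

*Proof.* Such a family $B_0$ exists: extend the fixed necks to a complete family missing the fixed scars, then replace the fixed necks by parallel copies.

Given a finite subposet, apply Lemma 3.1 to the necks occurring in it. Give each new sphere a neck germ and an unused label. For a move at $S$, and a family $B$ containing $S$, consider
$$B\subset B\cup\{\text{new necks}\}\supset (B\setminus S)\cup\{\text{new necks}\}.$$
The last family is complete. Indeed, cutting the middle family turns $W$ into a component $S^3$, and sewing $S$ back forms the connected sum of this $S^3$ with another component. Leave the families not containing $S$ unchanged. These assignments preserve order, so they define a homotopy of the subposet.

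After all moves, every family misses $B_0$. Give $B_0$ unused labels. Then $B\subset B\cup B_0\supset B_0$ is a null-homotopy. ∎

A *punctured manifold* is $U=\operatorname{int}N\setminus\{p_1,\dots,p_s\}$ with $N$ compact and connected. Its genus is $g(N)$. By (F1), we may also use disjoint locally tame trees as punctures.

Let $Y(U)$ be the simplicial complex whose simplices are the sets of disjoint spheres in $U$ with connected complement. Let $Y_{\ge m}(U)$ be its poset of simplices with at least $m$ vertices.

**Lemma 3.3.** *If $U$ has genus $g$, then $Y(U)$ is $(g-2)$-connected, and $Y_{\ge m}(U)$ is $(g-m-1)$-connected for $m\geq1$.*

*Proof.* We induct on $g$, the case $g=0$ being vacuous. Let $Y'$ be the complex of all finite sets of disjoint spheres that are individually nonseparating.

The complex $Y'$ is contractible. To see this, apply Lemma 3.1 to a finite subcomplex, with $B_0$ one nonseparating sphere. A move at a nonseparating sphere produces at least one nonseparating sphere, as one sees from mod 2 intersection numbers with a loop. Replacing the old sphere by that one is a homotopy. The subcomplex ends in the star of $B_0$.

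Call a simplex of $Y'$ *bad* if each of its spheres has different complementary components on its two sides. Let $\sigma$ be bad, with complementary components $U_1,\dots,U_c$, and put $J_\sigma=Y(U_1)*\cdots*Y(U_c)$. Every simplex outside $Y(U)$ is uniquely the union of a bad simplex $\sigma$ and a possibly empty simplex of $J_\sigma$: the spheres of $\sigma$ are the non-loop edges of its dual graph. So $Y'$ is built from $Y(U)$ by attaching $\sigma*J_\sigma$ along $\partial\sigma*J_\sigma$, in order of $\dim\sigma$.

We have $c\ge2$ and
$$\textstyle\sum_i g(U_i)=g-|\sigma|+c-1\ge g-\dim\sigma .$$
Each $g(U_i)$ is less than $g$, because $\sigma$ contains a nonseparating sphere. By induction $J_\sigma$ is $(g-\dim\sigma-2)$-connected, so $\partial\sigma*J_\sigma$ is $(g-2)$-connected. The attachments therefore do not change $\pi_i$ for $i\le g-2$. This proves the first claim.

The poset $Y_{\ge m}(U)$ is obtained from $Y_{\ge m+1}(U)$ by coning off the complexes $Y(U\setminus\rho)$ with $|\rho|=m$. These are $(g-m-2)$-connected, and the second claim follows by induction on $m$. ∎

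## 4. Stability

Fix $P$. Let $U$ be a punctured manifold with irreducible part $P$, genus $g$ and $s$ ordered punctures. Put $H_d(g,s)=H_d(\Gamma(U);\mathbb Z)$.

This group is canonically independent of $U$. Indeed, (F2) and (F3) give a homeomorphism between any two models that matches the punctures. A self-homeomorphism fixing each puncture can be made the identity near the punctures by a change inside arbitrarily small balls. By the support principle it acts trivially on homology.

**Theorem 4.1.** *Let $g\ge2d+2$ and $s\ge0$. Filling in a puncture gives an isomorphism $H_d(g,s+1)\to H_d(g,s)$. Sewing two punctures together gives an isomorphism $H_d(g,s+2)\to H_d(g+1,s)$.*

In view of (F4), this is a version of Lam's theorem [La]. We prove it for the exact maps and range that we need, following the strategy of [HW].

### 4.1 Tethered spheres

Assume $s\ge2$. In $S^3=(S^2\times\mathbb R)\cup\{\pm\infty\}$ put
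$$K_j=(S^2\times0)\cup(u_j\times[-\infty,\infty]),$$
where $u_1,u_2,\dots$ are distinct points of $S^2$. Fix germs at $-\infty$ and $+\infty$ of open embeddings into $N$, taking these points to $p_1$ and $p_2$.

A *tethered sphere of direction $j$* is a germ along $K_j$ of an open embedding into $U\cup\{p_1,p_2\}$ that extends the two fixed germs. The image of $K_j$ consists of a sphere and an arc, its *tether*.

Define a complex $T$ as follows. A simplex is a set of tethered spheres whose images meet only at $p_1,p_2$ and whose spheres form a simplex of $Y(U)$. The directions in a simplex $\sigma$ are distinct. Write $K_\sigma$ for the union of its images.

**Lemma 4.2.** *The complex $T$ is $k$-connected if $g\ge2k+3$.*

*Proof.* For simplices $\rho_0\subset\rho_1$ of $Y(U)$, let $L(\rho_0,\rho_1)\subset T$ be spanned by the vertices whose sphere lies in $\rho_0$ and whose tether misses the other spheres of $\rho_1$. This is a flag complex, with vertices coloured by $\rho_0$.

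It has the following *extension property*: given finitely many vertices and a colour $S$, some vertex of colour $S$ is adjacent to all the given vertices of other colours. To find it, choose an unused direction and a point of $S$ off the given tethers. Finitely many arcs cannot disconnect the 3-manifold $U\setminus\rho_1$. So we can join $p_1$ and $p_2$ to the two sides of $S$ by disjoint arcs avoiding the given tethers. Take these arcs smooth, in a smooth structure compatible with the chosen germs, and thicken them.

A properly $m$-coloured flag complex with the extension property is $(m-2)$-connected. Indeed, by induction on $m$ the links of vertices of the last colour are $(m-3)$-connected. So a sphere of dimension at most $m-2$ can be pushed off those vertices, and then coned off by one of them.

Put $m=k+2$, and let $I$ be the poset of intervals $[\rho_0,\rho_1]$ in $Y_{\ge m}(U)$, ordered by inclusion. By Lemma 3.3 it is $k$-connected, since $g-m-1\ge k$. Consider the downward closed relation
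$$\{(\sigma,[\rho_0,\rho_1]):\sigma\text{ is a simplex of }L(\rho_0,\rho_1)\}.$$
Its fibres over $I$ are $k$-connected, as just shown.

Its fibre over $\sigma$ is the interval poset of the poset of those $\rho\in Y_{\ge m}(U)$ that contain the spheres of $\sigma$ and otherwise miss $K_\sigma$. If $|\sigma|\ge m$, this poset has a least element. Otherwise it is $Y_{\ge m-|\sigma|}(U\setminus K_\sigma)$. As explained below, $U\setminus K_\sigma$ is a punctured manifold of genus $g-|\sigma|$, so this poset is $(g-m-1)$-connected. Both projections thus have $k$-connected fibres, and the lemma follows. ∎

Cutting $N$ along the spheres of $\sigma$ gives a connected manifold $N_\sigma$ with irreducible part $P$ and genus $g-|\sigma|$. The tethers become two disjoint locally tame trees, centred at $p_1$ and $p_2$. Thus $U\setminus K_\sigma$ has $s$ punctures. The stabiliser of $\sigma$ in $\Gamma(U)$ is $\Gamma(U\setminus K_\sigma)$.

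Suppose $\sigma$ and $\sigma'$ have the same directions. Their germs identify neighbourhoods of the trees in $N_\sigma$ and $N_{\sigma'}$. Restrict this identification to small ball neighbourhoods $D_1,D_2$ of the trees. By (F2) and (F3) it extends to a homeomorphism $N_\sigma\to N_{\sigma'}$ that is the identity near the other punctures. Sewing gives an element of $\Gamma(U)$ taking $\sigma$ to $\sigma'$. Hence orbits of simplices correspond to sets of at most $g$ directions. All such sets occur, by the construction of tethers above.

Define $\tau\colon H_d(g-1,s)\to H_d(g,s)$ by removing balls about the first two punctures and gluing in a twice-punctured $S^2\times[0,1]$. By (F2) it is independent of choices.

The inclusion of the stabiliser of $\sigma$ in that of a codimension-one face, possibly empty, induces $\tau$. Indeed, sewing back the omitted sphere joins $D_1$ and $D_2$ into $S^2\times[0,1]$, and the remaining tethers form two trees in it.

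### 4.2 Proof of Theorem 4.1

*Step 1: $\tau$ is onto for $g\ge2d+2$ and injective for $g\ge2d+3$.*

Let $\Delta$ be the full simplex on the infinite set of directions, and let $C_*(\Delta)$ be its augmented chain complex, which is exact. The action of $\Gamma(U)$ on $T$ gives a spectral sequence
$$E^1_{p,q}=C_p(\Delta)\otimes H_q(g-p-1,s)\quad(-1\le p\le g-1),\qquad d^1=\partial\otimes\tau .$$
By Lemma 4.2, $E^\infty_{p,q}=0$ for $p+q\le(g-3)/2$.

Assume the claim in degrees $q<d$. Powers of $\tau$ map row $q$ to the exact complex $C_*(\Delta)\otimes H_q(g,s)$. If $g-p\ge2q+3$, this map is bijective in columns at most $p$ and onto in column $p+1$. Thus $E^2_{p,q}=0$ whenever $q<d$ and $g-p\ge 2q+3$.

If $g\ge2d+2$, this covers all terms with $p+q=d$ and $q<d$. So $E^2_{-1,d}=E^\infty_{-1,d}=0$, and $\tau$ is onto.

If $g\ge2d+3$, it also covers $p+q=d+1$, $q<d$. So $E^2_{0,d}=0$. If $\tau y=0$ and $v$ is a vertex of $\Delta$, then $v\otimes y$ lies in the image of $\partial\otimes\tau$. Applying the augmentation of $C_0(\Delta)$ gives $y=0$.

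From now on let $g\ge 2d+2$.

*Step 2: filling a puncture when another remains.*

Deleting a tame arc between two punctures of $U$ defines a map $\mu\colon H_d(g,s-1)\to H_d(g,s)$. By (F1) and the support principle, filling either endpoint is a left inverse of $\mu$. When the arc is a tether, $\tau$ factors through $\mu$, so $\mu$ is onto. Hence filling $p_1$ and filling $p_2$ are the same isomorphism. After renumbering, this applies to any two punctures. It follows also that every $\mu$ is an isomorphism.

*Step 3: filling the last puncture.*

The group $\Gamma(N)$ acts on the semisimplicial set of ordered tuples of chart germs with distinct centres. This set is acyclic, since any cycle can be coned off with a new germ. By (F2) the action is transitive in each dimension. We obtain
$$E^1_{p,q}=H_q(g,p+1)\Longrightarrow H_{p+q}(g,0).$$
For $q\le d$, Step 2 shows that all face maps out of $E^1_{p,q}$ are the same isomorphism. So $d^1$ is alternately zero and bijective, and $H_d(g,1)\cong H_d(g,0)$.

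*Step 4: sewing.*

Let $U$ have genus $g+1$ and $s\ge2$ punctures, and let $v$ be a vertex of $T$ with sphere $S$. The inclusions $U\setminus K_v\subset U\setminus S\subset U$ factor $\tau$ as two maps $\mu$ followed by sewing. So sewing is an isomorphism for $s\ge2$. The cases $s=0,1$ follow because sewing commutes with filling other punctures. ∎

## 5. The surgery category

Consider the functions $x\colon\mathbb Z\to\{0,*,1\}$ with $x(a)=1$ for $a\ll0$ and $x(a)=0$ for $a\gg0$. They are the cells of a cube complex $C$. The cell $x$ has free coordinates $A(x)=x^{-1}(*)$, and its faces arise by changing stars to $0$ or $1$. The complex $C$ is an increasing union of finite-dimensional cubes, so it is contractible. Put
$$\nu(x)=\#\{a>0:x(a)=1\}-\#\{a\le0:x(a)\ne1\}.$$

**Definition.** Fix $P$ and $n\in\mathbb Z$. An object of $\mathcal W_n=\mathcal W_n(P)$ is a triple $(x,X,\varphi)$, where:

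- $x$ is a cell of $C$;
- $X$ is a nonempty compact manifold, possibly disconnected, with irreducible part homeomorphic to $P$ and with $c(X)-g(X)=n+\nu(x)$;
- $\varphi=(\varphi_a)_{a\in A(x)}$ is a family of disjoint necks in $X$.

A morphism $(x,X,\varphi)\to(x',X',\varphi')$ requires $x'$ to be a face of $x$. Cut the necks $\varphi_a$ with $x'(a)=1$, and forget those with $x'(a)=0$. The morphism is a homeomorphism from the result to $X'$ that takes the remaining necks to $\varphi'$.

We identify categories with their classifying spaces. Write $X^\circ$ for the interior of $X$ minus the cores of the necks. The automorphism group of $(x,X,\varphi)$ is $\Gamma(X^\circ)$.

Call a full subcategory $\mathcal V\subset\mathcal W_n$ *closed* if every morphism with source in $\mathcal V$ has target in $\mathcal V$. Such a category is opfibred over the face poset of $C$, and its fibres $\mathcal V_x$ are groupoids. By Thomason's theorem [Tho] it is the homotopy colimit of these fibres. Filtering by the skeleta of $C$ gives a natural spectral sequence
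$$E^1_{p,q}=\bigoplus_{|A(x)|=p}H_q(\mathcal V_x)\Longrightarrow H_{p+q}(\mathcal V),\qquad d^1=\sum_i(-1)^i(\partial^1_{a_i}-\partial^0_{a_i}).\tag{1}$$
Here $A(x)=\{a_1<\dots<a_p\}$, the map $\partial_a^1$ cuts the neck $a$, and $\partial_a^0$ forgets it.

We use two closed subcategories:

- $\mathcal C_{n,h}$, for $h\geq0$, consists of the objects with $X^\circ$ connected and of genus at least $h$.
- $\mathcal I_n$ consists of the objects for which every component of $X$ is irreducible.

**Proposition 5.1.** *The inclusions of $\mathcal C_{n,h}$ and $\mathcal I_n$ in $\mathcal W_n$ are homotopy equivalences.*

*Proof.* Let $\mathcal V$ be either subcategory, and let $w=(x,X,\varphi)$ be an object of $\mathcal W_n$. A *datum* $B$ on $w$ is a finite family of disjoint sites in $X^\circ$ with distinct labels, of the following kind. It determines objects $w[B]$ and $w_B$.

- For $\mathcal I_n$, the sites are necks with labels in $x^{-1}(0)$. The object $w[B]$ adds them to $\varphi$ and changes their coordinates to $*$. The object $w_B$ cuts them and changes their coordinates to $1$.
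- For $\mathcal C_{n,h}$, the sites are scars with labels in $x^{-1}(1)$. The object $w[B]$ sews them, adds the resulting necks to $\varphi$, and changes their coordinates to $*$. The object $w_B$ then forgets these necks and changes their coordinates to $0$.

In both cases there are canonical morphisms $w\leftarrow w[B]\to w_B$. Moreover,
$$w\in\mathcal V\ \Longrightarrow\ w[B]\in\mathcal V.\tag{2}$$
In the first case this holds because $X$ is unchanged. In the second, $X^\circ$ only loses finitely many points.

Let $\mathcal P(w)$ be the poset of data $B$ with $w_B\in\mathcal V$. By (2) and closedness, any datum containing an element of $\mathcal P(w)$ lies in $\mathcal P(w)$.

The poset $\mathcal P(w)$ is contractible. For $\mathcal I_n$ this is Lemma 3.2. For $\mathcal C_{n,h}$, take finitely many elements. Choose scars $B_0$, at new points and with new labels, whose sewing makes $X^\circ$ connected of genus at least $h$. Then $B\subset B\cup B_0\supset B_0$ is a null-homotopy.

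A morphism $w\to w'$ embeds $X^\circ$ in $X'^\circ$ and so transports data. Since $\mathcal V$ is closed, this makes $\mathcal P$ a functor. Let $\mathcal D$ be the Grothendieck construction of the interval posets. Its objects are $(w,B_1\subset B)$ with $B_1\in\mathcal P(w)$. Within a fibre there is a morphism to $(w,B_1'\subset B')$ when $B_1\subset B_1'\subset B'\subset B$. The fibres are contractible, so the projections
$$p\colon\mathcal D\to\mathcal W_n,\qquad p'\colon\mathcal D'=p^{-1}(\mathcal V)\to\mathcal V$$
are homotopy equivalences.

Define
$$m(w,B_1\subset B)=w[B],\qquad q(w,B_1\subset B)=w_{B_1}[B\setminus B_1].$$
These are functors. On a morphism in a fibre, both return the coordinates in $B\setminus B'$ to their original value, and $q$ also sends those in $B_1'\setminus B_1$ to the opposite value. The canonical morphisms give natural transformations $p\leftarrow m\to q$.

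By (2), $q$ takes values in $\mathcal V$, and so does $m|_{\mathcal D'}$. Write $i\colon\mathcal V\to\mathcal W_n$ for the inclusion. Then $iq\simeq p$, and $q|_{\mathcal D'}\simeq p'$ as maps to $\mathcal V$. Thus $q\colon\mathcal D\to\mathcal V$ has both a left and a right homotopy inverse. Hence $q$ is an equivalence, and so is $i$. ∎

**Proposition 5.2.** *Let $M$ be connected of genus $g$, and let $x$ be a vertex of $C$ with $(x,M)\in\mathcal W_n$. Then $B\Gamma(M)\to\mathcal W_n$ is an isomorphism on $H_d$ for $g\ge2d+2$.*

*Proof.* By Proposition 5.1 we may replace $\mathcal W_n$ by $\mathcal C_{n,g}$. For an object over a cell $y$ with $X^\circ$ connected, the genus of $X^\circ$ is
$$\gamma(y)=1-n-\nu(y)-|A(y)|.$$
So $\mathcal C_{n,g}$ lies over the subcomplex $C_g=\{y:\gamma(y)\ge g\}$.

This subcomplex is contractible. Changing a coordinate from $1$ to $*$ preserves $\gamma$, and changing it further to $0$ raises $\gamma$ by one. A nonempty finite subcomplex of $C_g$ lies in a cube $K\subset C$, say of dimension $k$, on which $\gamma$ varies by at most $k$. Move $k$ other coordinates from $1$ to $0$. This homotopy keeps the subcomplex in $C_g$, and ends in a translate of $K$ that lies wholly in $C_g$.

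By (F2) and (F3), the fibre over each $y\in C_g$ is a connected groupoid with homology $H_*(\gamma(y),2|A(y)|)$. The face maps fill two punctures or sew them together. By Theorem 4.1 they are isomorphisms in degrees $q\le d$. These rows of (1) therefore compute the homology of the contractible complex $C_g$ with local coefficients. So for $q\le d$ we have $E^2_{p,q}=0$ when $p>0$, and $E^2_{0,q}=H_q(\Gamma(M))$. ∎

For a closed connected irreducible $Z$, disjoint union with $Z$ is a functor
$$\iota_Z\colon\mathcal W_n(P)\to\mathcal W_{n+1}(P'),$$
where $P'=P\sqcup Z$, or $P'=P$ if $Z=S^3$.

Given $(x,M)$ as in Proposition 5.2, choose $a$ with $x(a)=1$. Let $y$ and $x'$ result from changing this coordinate to $*$ and to $0$. The object $(y,M\#Z,\text{connecting neck})$ maps to both $(x,M\sqcup Z)$ and $(x',M\#Z)$. Hence the following square commutes up to homotopy:
$$\begin{array}{ccc}B\Gamma(\operatorname{int}M\setminus\mathrm{pt})&\longrightarrow&B\Gamma(M\#Z)\\ \downarrow&&\downarrow\\ \mathcal W_n(P)&\xrightarrow{\ \iota_Z\ }&\mathcal W_{n+1}(P').\end{array}\tag{3}$$

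**Corollary 5.3.** *The functor $\iota_{S^3}\colon\mathcal W_n\to\mathcal W_{n+1}$ is a homology equivalence.*

*Proof.* Since $\nu$ takes every integer value on vertices, we may take $g$ arbitrarily large in (3). The other three maps are then isomorphisms in any given degree, by Theorem 4.1, Proposition 5.2 and the support principle. ∎

## 6. The homology of the irreducible subcategory

Let $\mathcal I_\infty\simeq\mathcal W_\infty$ be the mapping telescopes along $\iota_{S^3}$. The fibre of $\mathcal I_n$ over a vertex of $C$ is, for large $n$, the groupoid of manifolds homeomorphic to $P\sqcup\coprod_m S^3$, for a number $m$ that grows with $n$. Fixing the vertex gives a map
$$j\colon B\Gamma(P)\times B(G\wr\Sigma_\infty)\to\mathcal I_\infty .$$

**Theorem 6.1.** *The map $j$ is a homology equivalence.*

*Proof.* It suffices to work with coefficients in an arbitrary field. Put $R=H_*(G\wr\Sigma_\infty)$. We compute the $E^2$-page of the colimit over $n$ of the spectral sequences (1) for $\mathcal I_n$.

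For a finite set $A\subset\mathbb Z$, an *$A$-forest* is a disjoint union $X$ of a copy of $P$ and copies of $S^3$, with disjoint necks indexed by $A$, such that every $S^3$ component contains a neck. We allow $X=\emptyset$ when $P$ and $A$ are empty. Let $L(A)$ be the homology of the groupoid of $A$-forests.

Every neck in a forest bounds a ball. A *leaf* is the interior of a ball that is bounded by a neck and contains no other neck. Call a neck *isolated*, *outer* or *inner* according as two, one or none of its sides are leaves.

Each leaf contributes a direct factor $\Gamma(\mathbb R^3)$ to the automorphism group. This factor is acyclic. So when computing a map on homology we may restrict to automorphisms that are the identity on any chosen leaves.

*Step 1: removing spheres without necks.*

An object of $\mathcal I_n$ is a forest together with some number $m$ of neckless copies of $S^3$. These contribute a factor $G\wr\Sigma_m$ to its automorphism group. In the colimit, therefore,
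$$E^1=K\otimes R,\qquad K_p=\bigoplus_{|A(x)|=p}L(A(x)).$$

A face map creates a neckless $S^3$ only by cutting off a leaf or by forgetting an isolated neck. Automorphisms that are the identity on the leaves act trivially on the new spheres. On the old neckless spheres, the face map is conjugate to a standard inclusion of wreath products, which induces the identity of $R$.

Hence $d^1=d\otimes\mathrm{id}_R$, where $d$ is given by the formula in (1), with neckless spheres discarded. It remains to show that the inclusion of $L(\emptyset)=H_*(\Gamma(P))$ at one vertex is a quasi-isomorphism into $(K,d)$.

*Step 2: if $a$ is outer or isolated, then $\partial^0_a=\partial^1_a$ as maps to $L(A\setminus a)$.*

If $a$ is isolated, both maps delete its component. If $a$ is outer, $\partial^0_a$ keeps the closed ball formed by the leaf and its boundary, while $\partial_a^1$ collapses that ball to a point. The two results are isomorphic by a homeomorphism that is the identity outside an arbitrarily small neighbourhood of the ball. Restrict to automorphisms that are the identity on the leaf, and apply the support principle.

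*Step 3: removing isolated necks.*

Let $L'(A)\subset L(A)$ be the summand given by forests without isolated necks. An isolated neck is the only neck in a component $S^3$. Such a component is unique up to isomorphism and has acyclic automorphism group. Thus
$$L(A)=\bigoplus_{A'\subset A}L'(A').$$

Filter $K$ by the number $k$ of non-isolated necks. A face at an isolated neck preserves $k$, and every other face lowers it. By Step 2, the $k$-th graded piece is, up to a shift of degree by $k$,
$$\bigoplus_{|A'|=k}L'(A')\otimes C_*(C^{A'}).$$
Here $C_*$ denotes cellular chains, and $C^{A'}$ is the cube complex defined like $C$ but with coordinates $\mathbb Z\setminus A'$.

Each $C^{A'}$ is contractible, and the filtration is finite in each degree. So $K$ has the same homology as the complex
$$K'_k=\bigoplus_{|A|=k}L'(A),$$
whose differential is $\sum_i(-1)^i(\partial^1_{a_i}-\partial^0_{a_i})$ followed by the projection killing forests with isolated necks.

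In $K'$ the two faces at a neck land in the same summand. By Step 2, the terms at outer necks cancel. Only inner necks contribute.

*Step 4: contracting $K'$ in positive degrees.*

A forest occurring in $K'_k$ with $k>0$ has an outer neck, namely the boundary of an innermost ball. In particular the differential $K'_1\to K'_0=L(\emptyset)$ vanishes. We must show that $K'_{>0}$ is exact.

Cutting an inner neck creates no neckless sphere, so it raises the number of components of the forest by one. Forgetting it preserves that number. Filter by the number of components. This filtration is finite in each degree, because a forest with $k$ necks has at most $c(P)+k$ components. The associated graded differential is
$$d'=\sum_{a_i\text{ inner}}(-1)^{i+1}\partial^0_{a_i}.$$
It suffices to show that $d'$ is exact in positive degrees.

Forgetting an inner neck neither creates nor destroys a leaf. Indeed, if the merged region were an open ball, the forgotten neck would have bounded a leaf inside it. So the $d'$-complex splits as a direct sum over the nonempty set $O$ of labels of outer necks.

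Let $z$ be a cycle in the summand for $O$. Put $a=\min O$, and choose a label $b$ smaller than every label occurring in $z$. For forests whose labels all exceed $b$, define a functor $\theta$ by replacing the core of neck $a$ with a cylinder $S^2\times[0,1]$. The end of the cylinder next to the leaf is the new neck $a$, and the other end is the neck $b$. Homeomorphisms extend by the identity over the cylinder.

The neck $b$ is inner, and the other necks keep their types. The functor $\theta$ commutes with forgetting any other inner neck. Also $\partial_b^0\theta$ merely lengthens a collar, so it induces the identity on homology by the support principle. Since $b$ is the first label,
$$d'\theta z=z-\theta d'z=z .$$

Thus $K'_{>0}$ is exact. The $E^2$-page is concentrated in column $0$, where it equals $H_*(\Gamma(P))\otimes R$ through the inclusion of one vertex. ∎

## 7. Proofs of Theorems A and C

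### 7.1 The splitting map

For $w=(x,X,\varphi)\in\mathcal I_n$, let $P(w)$ be the union of the components of $X$ other than copies of $S^3$. It is homeomorphic to $P$. Each neck $a$ in $P(w)$ bounds a unique ball $D_a$, and these balls are nested or disjoint.

A morphism $w\to w'$ induces a quotient map $P(w)\to P(w')$, which collapses the maximal balls bounded by cut necks. This defines a functor to spaces.

We claim that $\operatorname{hocolim}_w P(w)\to\mathcal I_n$ is a bundle with fibre $P$ and trivialised boundary. Consider a simplex $w_0\to\dots\to w_k$, with barycentric coordinates $t_0,\dots,t_k$. If the neck $a$ of $P(w_0)$ is cut by $w_{i-1}\to w_i$, put $\lambda_a(t)=t_i+\dots+t_k$. If it is never cut, put $\lambda_a=0$. The pullback to this simplex is the quotient of $P(w_0)\times\Delta^k$ that collapses $D_a\times\{t\}$ whenever $\lambda_a(t)=1$.

Choose homotopies $h_a(\lambda)$ of $P(w_0)$, supported in slight enlargements of the $D_a$, that shrink $D_a$ radially. Thus $h_a(\lambda)$ is a homeomorphism for $\lambda<1$, and $h_a(1)$ collapses exactly $D_a$. Let $h_t$ be the composite of the maps $h_a(\lambda_a(t))$, applying those for inner balls first.

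The nontrivial point preimages of $h_t$ are exactly the maximal balls collapsed over $t$. So $(p,t)\mapsto(h_t(p),t)$ induces a homeomorphism from the quotient to $P(w_0)\times\Delta^k$. This proves the claim.

The trivialisations over simplices form a principal bundle for the singular simplicial group of $\mathrm{Homeo}_\partial(P)$. The construction is compatible with $\iota_{S^3}$. We obtain a classifying map
$$\mathfrak s\colon\mathcal W_\infty\simeq\mathcal I_\infty\to B\mathrm{Homeo}_\partial(P).$$
By construction, $\mathfrak sj$ is the projection to $B\Gamma(P)$ followed by the map of (F4).

### 7.2 Proof of Theorem A

The map $j$ is a homology equivalence and $Q_0(BSO(4)_+)$ is an infinite loop space. So there is a map $\alpha\colon\mathcal W_\infty\to Q_0(BSO(4)_+)$, unique up to homotopy, with $\alpha j\simeq\beta\circ\mathrm{pr}_2$. By (F4) and (F5), $(\mathfrak s,\alpha)\circ j$ is a homology equivalence. Hence so is $(\mathfrak s,\alpha)$.

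Choose $n$ and a vertex $x$ with $(x,M)\in\mathcal W_n$. By Proposition 5.2 and Corollary 5.3, the composite
$$B\Gamma(M)\to\mathcal W_n\to\mathcal W_\infty\to B\mathrm{Homeo}_\partial(P)\times Q_0(BSO(4)_+)\tag{4}$$
is an isomorphism on $H_d$ for $g\ge2d+2$.

The map $B\Gamma(M)\to B\mathrm{Homeo}_\partial(M)$ is acyclic. It is therefore the plus construction with respect to the subgroup $\Gamma_0$ of homeomorphisms isotopic to the identity. The group $\Gamma_0$ is uncountable and simple [Fi], while the fundamental group of the target of (4) is countable. So (4) kills $\Gamma_0$, and it factors up to homotopy through $B\mathrm{Homeo}_\partial(M)$. Replacing homeomorphisms by diffeomorphisms using (F4) finishes the proof. ∎

### 7.3 Proof of Theorem C

Let $P^{(i)}$ be the irreducible part of $M_i$. Choose vertices $x_i$ successively, with $x_{i+1}=x_i'$ as in (3). Proposition 5.2, Corollary 5.3 and Theorem 6.1 give maps
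$$H_*(\Gamma(M_i\setminus\mathrm{pt}))\to H_*(\mathcal W_\infty(P^{(i)}))\cong H_*\big(\Gamma(P^{(i)})\times G\wr\Sigma_\infty\big).\tag{5}$$
With Theorem 4.1, they are isomorphisms in a range of degrees tending to infinity.

We check that they are compatible with stabilisation on the left and with the inclusions $\Gamma(P^{(i)})\subset\Gamma(P^{(i+1)})$ on the right.

If $Z=Z_{i+1}$ is irreducible, this follows from (3), since $\iota_Z$ commutes with $\iota_{S^3}$ and with $j$.

If $Z=S^1\times S^2$, place a nonseparating neck in the new summand, over the edge from $x_i$ to $x_{i+1}$. This object maps to both $(x_i,M_i\#S^3)$ and $(x_{i+1},M_{i+1})$. Compatibility follows from this and the support principle.

The colimit of the right side of (5) is the homology of the restricted product of the groups $\Gamma(Z)\wr\Sigma_\infty$, over all closed irreducible $Z$ including $S^3$. By (F4) and (F5), this is the homology of the weak product of the spaces $Q_0(B\mathrm{Diff}^+(Z)_+)$. That weak product is the space in Theorem C. ∎

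## 8. Proof of Theorem B

Put $\pi=\pi_0\mathrm{Homeo}_\partial(P)$. We prove that Theorem A also holds on the $\pi$-covers.

Let $X$ have irreducible part $P$. For a complete family $B$, let $P_B$ be the result of cutting $B$ and discarding copies of $S^3$. For $B\subset B'$, the collapse $P_B\to P_{B'}$ determines an isotopy class of homeomorphisms, compatibly with composition. This is parallel transport in the bundle of §7.1.

By Lemma 3.2, an isotopy class of homeomorphisms $P_B\to P$ for one $B$ extends uniquely to a compatible choice for all $B$. Call such a choice a *marking* of $X$. Markings form a $\pi$-torsor and have three properties.

**(a)** *Cutting and sewing give bijections of markings, and these commute at disjoint sites.* Use complete families containing the necks concerned. The choice does not matter, by Lemma 3.2 applied to the cut manifold with its scars.

**(b)** *A homeomorphism supported in a ball preserves markings.* Choose $B$ missing the ball and use the Alexander trick.

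**(c)** *If $X$ is connected, then $\Gamma(X)$ acts transitively on its markings.* Write $X$ as the connected sum of $(S^1\times S^2)^{\#g(X)}$ with the $P_i$, using one parametrised ball in each $P_i$. By (F2), every element of $\pi$ has a representative that permutes these parametrised balls. By (F2) again, the permutation extends over the remaining piece of $X$.

Now apply the arguments of §§4–6 to marked manifolds and marking-preserving homeomorphisms. The surgery functors are defined by (a). The complexes and posets of spheres, tethers and surgery data are unchanged. So are the factors $G\wr\Sigma_m$, since copies of $S^3$ carry no marking data.

Those arguments produce homeomorphisms in only two ways. The first is by (F2) and (F3), which hold for marked manifolds by (b) and (c). The second is by modifications inside balls: near punctures and trees, in a punctured $S^3$ summand, and in the leaves and collars of a forest. These preserve markings by (b). Hence Proposition 5.2, Corollary 5.3 and Theorem 6.1 hold for the marked categories, with $\Gamma(M)$ and $\Gamma(P)$ replaced by the stabilisers of markings.

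The marked category is a principal $\pi$-cover of $\mathcal W_n$. Taking $B=\emptyset$ over $\mathcal I_n$ identifies it with the pullback under $\mathfrak s$ of the universal cover $\widetilde B$ of $B\mathrm{Homeo}_\partial(P)$. Acyclic maps remain acyclic on covers. Therefore the lift of the map in Theorem A,
$$E=B\mathrm{Diff}_\partial(M)\times^h_{B\mathrm{Diff}_\partial(P)}\widetilde B\longrightarrow\widetilde B\times Q_0(BSO(4)_+),$$
is an isomorphism on $H_i$ for $g\ge2i+2$.

If $g\ge2d+4$, the relative homology of this map vanishes through degree $d+1$. It is a map over the simply connected space $\widetilde B$. In the relative Serre spectral sequence, the lowest nonzero relative homology group of the map of fibres survives to the abutment. So the relative homology of $\operatorname{hofib}(\mathfrak s)\to Q_0(BSO(4)_+)$ also vanishes through degree $d+1$. This map is therefore an isomorphism on $H_d$. ∎
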